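\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Gromov's theorem without a geometric structure?]{Gromov's representation theorem without a geometric structure?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Gromov proved that a closed manifold has a large fundamental group if
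  a non-compact simple Lie group acts on it analytically, preserving a
  volume and a rigid geometric structure. A basic question in the Zimmer
  program is whether the invariant volume alone restricts the
  fundamental group, and in particular whether the manifold can be simply
  connected. We show that there is no restriction. Every non-compact
  simple Lie group has an analytic, locally free, ergodic,
  volume-preserving action on a closed manifold with any prescribed
  finitely presented fundamental group. The example is obtained from a
  compact homogeneous space by turning a loop transverse to the orbits
  into a vanishing cycle.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gromov's theorem for geometric actions}
A non-compact simple Lie group $L$ acts on many closed simply connected
manifolds, such as spheres and complex flag manifolds. These familiar
actions do not preserve a volume. The standard volume-preserving actions
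are the homogeneous ones: $L$ is a subgroup of a Lie group $H$, and it
acts by translations on $H/\Lambda$, where $\Lambda$ is a cocompact
lattice. Here the fundamental group is large, and by a theorem of
Gromov this is unavoidable when the action also preserves a {\em rigid
geometric structure}, for example an affine connection or a
pseudo-Riemannian metric. In this paper, ``analytic'' means real analytic.

\begin{proposition}\label{prop:Gromov}
  {\rm(Gromov's representation theorem \cite{Gro})} Let $L$ be a connected
  non-compact simple Lie group with finite center. Suppose $L$ acts
  analytically and non-trivially on a closed connected manifold $X$,
  preserving a volume form and an analytic rigid geometric structure of
  algebraic type. Then $\pi_1(X)$ has a finite-dimensional linear
  representation whose Zariski closure contains a group locally
  isomorphic to $L$. In particular, $\pi_1(X)$ is infinite.
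\end{proposition}

\noindent Accounts of this result can be found in \cite{DG} and \cite{ZM}.

\subsection{Rigidity without a geometric structure}
One aim of the Zimmer program is to decide how much of this rigidity
comes from the group $L$ and the volume alone, especially when $L$ has
real rank at least two. Zimmer \cite{Zim} and Lubotzky--Zimmer \cite{LZ}
proved strong results on the linear representations of $\pi_1(X)$ without
a geometric structure. However, they assume that a representation with
infinite image is given, together with an ``engaging'' condition on the
lifts of the action to covers of $X$. This leaves open whether $\pi_1(X)$
must have such a representation, and even whether $X$ can be simply
connected. See \cite{Fis} and \cite{ZM} for this circle of questions. We
answer both questions, for groups of every rank. Recall that an action is
{\em locally free} if all its stabilizers are discrete.

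\begin{theorem}\label{thm:main}
  Let $n\geq 2$ and let $Q$ be a finitely presented group, for instance
  the trivial group. There is a closed connected analytic manifold $X$ of
  dimension $2(n+1)(n+3)$ with $\pi_1(X)\simeq Q$, and an analytic action
  of $\SL_n(\C)$ on $X$, such that
  \begin{enumerate}
  \item \label{part1} the action is locally free and preserves an
    analytic volume form,
  \item \label{part2} the action is mixing, so that every closed
    non-compact subgroup acts ergodically, and
  \item \label{part3} there is a compact orbit whose fundamental group
    is infinite and maps trivially to $\pi_1(X)$.
  \end{enumerate}
  Consequently, every connected non-compact simple Lie group has an
  analytic, locally free, ergodic, volume-preserving action on a closed
  manifold with fundamental group $Q$.
\end{theorem}

To our knowledge, no non-trivial smooth volume-preserving action of a
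non-compact simple Lie group on a closed simply connected manifold was
known, even for $\SL_2(\R)$.

The proof has a parallel in foliation theory. By Novikov's theorem
\cite{Nov}, the leaves of a taut foliation on a three-manifold are
$\pi_1$-injective and its closed transversals are not contractible.
Venugopalan \cite{Ven} showed that both statements fail in dimension five
for {\em strong symplectic foliations}, that is, foliations with a closed
two-form that is symplectic on the leaves. She kills a loop by making it
the vanishing cycle of a singular fibration, in such a way that the
structure along the leaves extends over the singular fibers. We do something
similar for the orbit foliation of $\SL_n(\C)$ on $H/\Lambda$. The structure
to be extended is now the action together with its volume, and for this
we use the model in Remark
\ref{rem:model}. A single vanishing cycle suffices: by Margulis' normal
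subgroup theorem, killing one loop kills a finite index subgroup of
$\Lambda$.

The closest earlier constructions are those of Katok--Lewis \cite{KL} for
lattices and of Benveniste \cite{Ben} for connected groups; see also
\cite{Fis2,FW}. They blow up invariant submanifolds and glue along the
exceptional sets, and they keep a smooth invariant volume by using a
power of the distance as the new radial coordinate. For connected groups
these operations leave the fundamental group infinite. Our surgery along
a $0$-sphere is their gluing. The new operation is the surgery along a
circle.

Theorem \ref{thm:main} also says something about foliations. It
shows that in high codimension there is no Novikov-type restriction on
the fundamental group, even when the leaves are hyperbolic surfaces.

\begin{theorem}\label{thm:fol}
  Let $D$ be a symmetric space of non-compact type and $Q$ a finitely
  presented group. There is a closed manifold $M$ with $\pi_1(M)\simeq Q$
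  and an analytic foliation $\F$ on $M$, with a leafwise metric and a
  holonomy-invariant transverse volume, such that every leaf is
  isometrically covered by $D$. If $D$ is Hermitian, then $M$ has a closed
  two-form that restricts to the K\"ahler form on each leaf.
\end{theorem}

Our actions are still homogeneous on an invariant open dense set. So
they are consistent with the conjectural picture in which higher rank
actions are assembled from algebraic pieces \cite{Fis}. We also have no
control over the higher homotopy groups of $X$, and our method does not
decide the following.

\begin{question}
  Can a non-compact simple Lie group act smoothly and non-trivially on a
  sphere, preserving a volume form?
\end{question}

Section \ref{sec2} develops the equivariant surgery. In Section
\ref{sec3} we apply it to an arithmetic quotient of $\SL_{n+2}(\C)$ and
prove the two theorems.

\section{Equivariant vanishing cycles}\label{sec2}
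The main result of this section is Proposition \ref{prop:surgery}. It says
that if an action contains a family of compact orbits with parameter
space $Y$, then a surgery on $Y$ extends to a surgery on the action. We
first give the definitions and the local model.

Throughout, $G:=\SL_n(\C)$. This group is simply connected, and it
preserves the Lebesgue measure in every finite-dimensional real
representation. A {\em volume} is a nowhere vanishing analytic density.
We use the following standard consequences of Grauert's embedding theorem
\cite{Gra}. An analytic manifold has an analytic Riemannian metric, and
smooth maps and sections can be approximated by analytic ones. Hence
volumes and analytic tubular neighborhoods exist, and an analytic vector
bundle that is smoothly trivial is analytically trivial.

\begin{definition}
  A {\em $G$-manifold} is a closed connected analytic manifold $X$ with an
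  analytic action of $G$ that preserves a volume $\mu$, and all of whose
  stabilizers are discrete and torsion-free.
\end{definition}

Since $G$ is not compact, an invariant submanifold need not have small
invariant neighborhoods. We therefore work with germs. Let $G$ act on a
manifold $P$, and let $V$ be a real representation of $G$. A map $\Phi$
defined near $P\times\{0\}\subset P\times V$ is {\em equivariant along
$P$} if $\Phi(gx)=g\Phi(x)$ for all $(g,x)$ in some neighborhood of
$G\times P\times\{0\}$ in $G\times P\times V$. Functions that are {\em
invariant along $P$} are defined in the same way.

\begin{definition}\label{def:family}
  An {\em orbit family} $(O,Y,W,\Phi)$ in a $G$-manifold $X$ consists of a
  quotient $O=G/\Gamma$ by a cocompact lattice, a connected analytic
  manifold $Y$ on which $G$ acts trivially, a non-zero real representation
  $W$ of $G$, and an analytic map $\Phi$ from a neighborhood of
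  $O\times Y\times\{0\}$ in $O\times Y\times W$ to $X$, such that
  \begin{enumerate}
  \item $\Phi$ is a local diffeomorphism,
  \item $\Phi$ is injective on $O\times Y\times\{0\}$, and
  \item $\Phi$ is equivariant along $O\times Y$.
  \end{enumerate}
  The manifold $Y$ may be non-compact. We identify $O\times Y$ with its
  image in $X$.
\end{definition}

\begin{remark}\label{rem:model}
  {\rm(The local model)} Let $V$ be a real representation of $G$ of
  dimension $d$. Fix a Euclidean norm on $V$, not assumed invariant, with
  unit sphere $S(V)$. Let $k\in\{0,1\}$ and $\beta:=d/(k+1)$. The map
  \begin{equation}\label{eq:kappa}
    \begin{gathered}
    \kappa:\bS^k\times(V\setminus\{0\})\to(\R^{k+1}\setminus\{0\})\times S(V),\\
    (y,v)\mapsto (z,u):=\bigl(|v|^{\beta}y,\ v/|v|\bigr)
    \end{gathered}
  \end{equation}
  is an analytic diffeomorphism. It carries the action $g(y,v)=(y,gv)$ to
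  \begin{equation}\label{eq:action}
    g(z,u)=\bigl(|gu|^{\beta}z,\ gu/|gu|\bigr),
  \end{equation}
  and this formula defines an analytic action on all of
  $\R^{k+1}\times S(V)$. Let $dy$ and $du$ be the standard volumes on the
  spheres, and put $r=|v|$, $\rho=|z|=r^\beta$. Then
  $\rho^k\,d\rho=\beta r^{d-1}dr$, and so
  \begin{equation}\label{eq:vol}
    \kappa^*(dz\,du)=\beta\,dy\,dv.
  \end{equation}
  Thus both the action and the volume extend across $\{z=0\}$.

  For $k=1$, the map $(z,u)\mapsto(|z|^2,u)$ is a singular circle
  fibration over $[0,\infty)\times S(V)$. Its regular fibers are the
  circles $\bS^1\times\{v\}$, and they are pinched to points over the
  boundary. In this sense the circle $\bS^1$ has become a vanishing cycle.
\end{remark}

To insert this model into a $G$-manifold, we need coordinates in which the
action is linear and the volume is standard at the same time. The next
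lemma provides them.

\begin{lemma}\label{lem:moser}
  {\rm(Normalizing the volume)} Let $G$ act analytically on a manifold $P$,
  preserving a volume $\mu_P$, and let $V$ be a real representation of
  dimension $d\geq1$. Let $J$ be a positive analytic function defined near
  $P\times\{0\}\subset P\times V$ and invariant along $P$. Then there is an
  analytic diffeomorphism $\psi(p,v)=(p,F(p,v)v)$, with $F>0$, between
  neighborhoods of $P\times\{0\}$, which is equivariant along $P$ and
  satisfies $\psi^*(\mu_P\,dv)=J\mu_P\,dv$.
\end{lemma}

\begin{proof}
  Shrink the domain of $J$ so that it is star-shaped in $v$, and define a
  positive analytic function $F$ by
  \[F(p,v)^d=d\int_0^1t^{d-1}J(p,tv)\,dt.\]
  The action on $V$ is linear, so $F$ is invariant along $P$ and $\psi$ is
  equivariant along $P$. Since $F>0$, the map $\psi$ is a local
  diffeomorphism along $P\times\{0\}$. It preserves each ray
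  $\{p\}\times\R_+u$, $u\in S(V)$, and on this ray it is the increasing map
  $r\mapsto R$ given by
  \[R^d=d\int_0^rs^{d-1}J(p,su)\,ds.\]
  Hence $\psi$ is injective, and $R^{d-1}dR=J\,r^{d-1}dr$. This is the
  required identity in polar coordinates.
\end{proof}

\begin{proposition}\label{prop:surgery}
  Let $X$ be a $G$-manifold with an orbit family $(O,Y,W,\Phi)$, where
  $\dim Y\geq4$. Let $S\subset Y$ be an analytically embedded framed
  $k$-sphere, $k\in\{0,1\}$, and let $N:=O\times S\subset X$. Then there is
  a $G$-manifold $X'$ with the following properties.
  \begin{enumerate}
  \item\label{s1} There is a closed invariant submanifold $C\subset X'$ of
    codimension $k+1$ such that $X'\setminus C=X\setminus N$, with the
    same action and the same volume.
  \item\label{s2} $X'$ has an orbit family $(O,Y',W,\Phi')$, where $Y'$ is
    the result of surgery on $Y$ along $S$. The two families agree on
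    $O\times(Y\setminus S)$.
  \item\label{s3} If $k=1$, then $\pi_1(X')$ is the quotient of $\pi_1(X)$
    by the normal closure of the loop $\{p\}\times S$, $p\in O$.
  \item\label{s4} If $k=0$ and $\pi_1(O)\to\pi_1(X)$ is trivial, then
    $\pi_1(X')=\pi_1(X)*\Z$. The new factor is generated by a loop in
    $\{p\}\times Y'$ that runs once through the tube added to $Y$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  We begin by choosing coordinates near $N$. Let $dp$ be an invariant
  volume on $O$ and $\nu$ any volume on $Y$. Write
  $\Phi^*\mu=J\,dp\,\nu\,dw$. Since $\mu$ and $dp\,\nu\,dw$ are both
  invariant, $J$ is invariant along $O\times Y$. We apply Lemma
  \ref{lem:moser} and replace $\Phi$ by $\Phi\circ\psi^{-1}$, so that
  $J=1$.

  Let $j:=\dim Y-k\geq3$. Choose an analytic tubular neighborhood $f(y,a)$
  of $S$ in $Y$, defined for $y\in\bS^k$ and small $a\in\R^j$, that induces
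  the given framing up to homotopy. By Lemma \ref{lem:moser} for the
  trivial action, we may assume $f^*\nu=dy\,da$. Put $V:=\R^j\oplus W$,
  where $G$ acts trivially on $\R^j$, and choose a Euclidean norm for which
  the sum is orthogonal. Its dimension $d$ is at least $3$. As $N$ is
  compact, for small $\eps>0$ the map
  \[e:O\times\bS^k\times\{v\in V:|v|<\eps\}\to X,\quad
    e(p,y,a+w):=\Phi(p,f(y,a),w)\]
  is an open embedding. It is equivariant along $O\times\bS^k$, and
  $e^*\mu=dp\,dy\,dv$.

  Next we define $X'$. Let $\beta=d/(k+1)$ and
  \[U:=O\times\{z\in\R^{k+1}:|z|<\eps^\beta\}\times S(V),\qquad
    C:=U\cap\{z=0\}.\]
  Glue $U$ to $X\setminus N$ by identifying $e(p,y,v)$ with
  $(p,\kappa(y,v))$ for $0<|v|<\eps$. This replaces the compact region
  $\{|v|\leq\eps/2\}$ of $X$ by the compact region
  $\{|z|\leq(\eps/2)^\beta\}$ of $U$, so the result $X'$ is a closed
  connected analytic manifold. By \eqref{eq:vol}, the volume $\mu$ extends
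  over $C$ as the volume $\beta^{-1}dp\,dz\,du$ on $U$.

  The set $N$ is invariant, so $G$ acts on $X\setminus N$. Let $G$ act on
  $C$ by $g(p,0,u)=(gp,0,gu/|gu|)$. Together these define an action on
  $X'$. If $g$ ranges over a compact subset of $G$, then
  $g\,e(p,y,v)=e(gp,y,gv)$ for all $(p,y)$ and all sufficiently small $v$.
  Therefore, near $G\times C$, the action is given by translation on $O$ and
  by \eqref{eq:action} on the other two factors. So it is analytic. It
  preserves the volume on the dense set $X\setminus N$, and hence
  everywhere. The stabilizer of $(p,0,u)$ is contained in that of $p\in O$,
  which is a stabilizer for the action on $X$, and so it is discrete and
  torsion-free. Thus $X'$ is a $G$-manifold satisfying \eqref{s1}.

  We now construct the new orbit family. The surgered manifold $Y'$ is the
  union of $Y\setminus S$ and
  \[T:=\{z'\in\R^{k+1}:|z'|<(\eps/2)^\beta\}\times\bS^{j-1},\]
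  where $f(y,a)$ is identified with $(z',b)=(|a|^\beta y,\ a/|a|)$ for
  $0<|a|<\eps/2$. Let $E\to Y'$ be the vector bundle obtained by gluing
  $(Y\setminus S)\times W$ to $T\times W$ by $w'=w/|a|$. It is the tensor
  product of $W$ with a real line bundle whose transition function is
  positive. Hence $E$ is analytically and equivariantly isomorphic to
  $Y'\times W$.

  It is therefore enough to define $\Phi'$ near the zero section of
  $O\times E$. Over $Y\setminus S$, let $\Phi'$ be the restriction of $\Phi$
  to the complement of $\Phi^{-1}(N)$. Over $T$, for $|w'|<1$, let
  \begin{equation}\label{eq:newfamily}
    \Phi'(p,z',b,w'):=\Bigl(p,\ |b+w'|^\beta z',\ \frac{b+w'}{|b+w'|}\Bigr)\in U.
  \end{equation}
  On the overlap we have $v=a+w=|a|(b+w')$ and $|v|<\eps$, so the two
  definitions agree by \eqref{eq:kappa}. The map \eqref{eq:newfamily} is a
  local diffeomorphism, and $\Phi'$ is injective on the zero section.
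  Finally, $G$ fixes $b$. So for $u=(b+w')/|b+w'|$ we have
  \[|gu|=\frac{|b+gw'|}{|b+w'|},\qquad \frac{gu}{|gu|}=\frac{b+gw'}{|b+gw'|}.\]
  By \eqref{eq:action}, it follows that
  $g\,\Phi'(p,z',b,w')=\Phi'(gp,z',b,gw')$ near the points of the zero
  section with $z'=0$. At all other points of the zero section,
  equivariance is inherited from $\Phi$. This proves \eqref{s2}.

  It remains to compute the fundamental group. Since $N$ has codimension
  $d\geq3$, we have $\pi_1(X\setminus N)=\pi_1(X)$. Also $S(V)$ is simply
  connected, so $\pi_1(U)=\pi_1(O)$. If $k=1$, then $U\setminus C$ is
  connected and has fundamental group $\pi_1(O)\times\Z$. The map to
  $\pi_1(U)$ is the projection, and the generator of $\Z$ maps to the class
  of $\{p\}\times S$ in $\pi_1(X)$. Van Kampen's theorem gives \eqref{s3}.
  If $k=0$, then $U$ is a cylinder over $O\times S(V)$, attached to
  $X\setminus N$ along its two ends. So $\pi_1(X')$ is generated by
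  $\pi_1(X)$ and a loop running once through the cylinder, which
  conjugates the two images of $\pi_1(O)$, with no further relations. Both
  images are trivial by hypothesis, and \eqref{s4} follows.
\end{proof}

\section{The example}\label{sec3}
We first construct a simply connected example, using one vanishing cycle.
We then prove Theorem \ref{thm:main} by further surgeries, which add the
generators and relations of $Q$. Let $H:=\SL_{n+2}(\C)$, and regard
$G\times\SL_2(\C)$ as a block diagonal subgroup of $H$. We call a
$G$-manifold {\em almost homogeneous} if it has an invariant open set of
full measure that is isomorphic, by an equivariant volume-preserving
diffeomorphism, to an invariant open set of full measure in $H/\Lambda$
for some lattice $\Lambda\subset H$. By Proposition \ref{prop:surgery}
\eqref{s1}, this property is preserved by surgery.

\begin{proposition}\label{prop:sc}
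  There is a simply connected, almost homogeneous $G$-manifold that has an
  orbit family whose parameter space is an open six-dimensional ball.
\end{proposition}

\begin{proof}
  We start with a homogeneous space. The field $\Bbbk:=\Q(\sqrt[3]{2})$ has
  one real place and one complex place. Let $\ell:=\Bbbk(\sqrt{-1})$, with
  ring of integers $\mathcal O_\ell$, and let $x\mapsto\bar x$ be the
  non-trivial automorphism of $\ell$ over $\Bbbk$. For $m\geq2$ put
  \[\Lambda_m:=\{g\in\SL_m(\mathcal O_\ell):\ \bar g^{\,T}g=1,\
    g\equiv1 \bmod 3\}.\]
  This is an arithmetic subgroup of a special unitary group over $\Bbbk$.
  That group is $\operatorname{SU}(m)$ at the real place, so it is
  anisotropic, and it is $\SL_m(\C)$ at the complex place. By the theorem
  of Borel and Harish-Chandra \cite{BHC}, $\Lambda_m$ is a cocompact lattice
  in $\operatorname{SU}(m)\times\SL_m(\C)$. Fix an embedding $\ell\to\C$
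  that is not real on $\Bbbk$. Since $\operatorname{SU}(m)$ is compact,
  this embedding realizes $\Lambda_m$ as a cocompact lattice in
  $\SL_m(\C)$. The congruence condition makes it torsion-free, by
  Minkowski's lemma. Write $\Lambda:=\Lambda_{n+2}$. From the definition,
  \begin{equation}\label{eq:block}
    \Lambda\cap(G\times\SL_2(\C))=\Lambda_n\times\Lambda_2.
  \end{equation}

  The quotient $X_0:=H/\Lambda$ is a $G$-manifold with the Haar volume, and
  $\pi_1(X_0)=\Lambda$ because $H$ is simply connected. Put
  $O_0:=G/\Lambda_n$ and $Y_0:=\SL_2(\C)/\Lambda_2$. By \eqref{eq:block},
  $O_0\times Y_0$ embeds in $X_0$. Since $G$ is semisimple, the subalgebra
  $\mathfrak{sl}_n(\C)\oplus\mathfrak{sl}_2(\C)$ has an $\Ad(G)$-invariant
  real complement $W$ in $\mathfrak{sl}_{n+2}(\C)$. The map
  \[\Phi_0(x,w):=\exp(w)\,x,\qquad x\in O_0\times Y_0,\ w\in W,\]
  satisfies $\Phi_0(gx,\Ad_gw)=g\,\Phi_0(x,w)$, and it is a local
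  diffeomorphism near $w=0$. So it defines an orbit family in $X_0$.

  Now we create the vanishing cycle. Choose $\gamma\neq1$ in
  $\Lambda_2=\pi_1(Y_0)$. As $Y_0$ is orientable and six-dimensional, the
  conjugacy class of $\gamma$ is represented by an analytically embedded
  circle with trivial normal bundle. Let $X_1$ be the $G$-manifold obtained
  by applying Proposition \ref{prop:surgery} to this circle. Then
  \[\pi_1(X_1)=\Lambda/\Lambda',\]
  where $\Lambda'$ is the normal closure of $\operatorname{diag}(1,\gamma)$
  in $\Lambda$. Margulis' normal subgroup theorem \cite{Mar} states that a
  normal subgroup of a lattice in a connected simple Lie group with finite
  center and real rank at least two is either finite or of finite index.
  The group $H$ has real rank $n+1\geq3$, and $\gamma$ has infinite order.
  So $\Lambda'$ has finite index, and $\pi_1(X_1)$ is finite.

  Let $q:X_2\to X_1$ be the universal cover. It is a closed manifold, and
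  the action lifts to it because $G$ is simply connected. Stabilizers in
  $X_2$ are subgroups of stabilizers in $X_1$, so $X_2$ is a $G$-manifold.
  Over $X_1\setminus C=X_0\setminus N$, the map $q$ is the connected
  covering associated with the subgroup $\Lambda'$ of
  $\pi_1(X_0\setminus N)=\Lambda$. It is therefore isomorphic to the
  restriction of the covering $H/\Lambda'\to H/\Lambda$. This isomorphism
  preserves volume. It is also equivariant, because an action of a
  connected group has at most one lift to a covering space. Hence $X_2$ is
  almost homogeneous.

  Finally, let $(O_0,Y_1,W,\Phi_1)$ be the orbit family in $X_1$ given by
  Proposition \ref{prop:surgery}, and let $B\subset Y_1$ be an open ball.
  Let $\Gamma$ be the kernel of $\Lambda_n=\pi_1(O_0)\to\pi_1(X_1)$, and put
  $O:=G/\Gamma$. This is a finite cover of $O_0$, and each component of
  $q^{-1}(O_0\times B)$ is equivariantly isomorphic to $O\times B$. On a
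  neighborhood of $O\times B\times\{0\}$ that is star-shaped in $W$, the map
  $\Phi_1$ lifts to a local diffeomorphism into $X_2$ extending the
  inclusion of one such component. The lift is equivariant along
  $O\times B$ by the uniqueness of lifts. This is the required orbit family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Write $Q=\langle x_1,\dots,x_r\mid R_1,\dots,R_s\rangle$. We consider
  almost homogeneous $G$-manifolds $X$ with an orbit family $(O,Y,W,\Phi)$
  such that
  \begin{itemize}
  \item[(a)] $Y$ is orientable and six-dimensional,
  \item[(b)] $\pi_1(O)\to\pi_1(X)$ is trivial, and
  \item[(c)] $\pi_1(\{p\}\times Y)\to\pi_1(X)$ is an isomorphism.
  \end{itemize}
  Proposition \ref{prop:sc} gives such a manifold with trivial fundamental
  group.

  Apply Proposition \ref{prop:surgery} to a $0$-sphere in $Y$, framed so
  that $Y'$ is orientable. This adds a free factor $\Z$ to both $\pi_1(Y)$
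  and $\pi_1(X)$, generated by the same loop. So (a), (b) and (c) continue
  to hold. After $r$ such surgeries, both groups are free on
  $x_1,\dots,x_r$.

  By (a) and (c), the word $R_1$ is now represented by an analytically
  embedded circle in $Y$ with trivial normal bundle. Surgery on this circle
  divides both $\pi_1(Y)$ and $\pi_1(X)$ by the normal closure of $R_1$, and
  again preserves (a), (b) and (c). We repeat this for $R_2,\dots,R_s$. The
  result is an almost homogeneous $G$-manifold $X$ with $\pi_1(X)\simeq Q$,
  of dimension $\dim_\R H=2(n+1)(n+3)$.

  Every loop in $X$ is homotopic into $\{p\}\times Y$. Along this
  submanifold $TX\simeq T_pO\oplus TY\oplus W$ is orientable. So $X$ is
  orientable and its volume is given by a form, which proves \eqref{part1}.
  For \eqref{part3}, take the orbit $O\times\{y\}$ for any $y\in Y$. Its
  fundamental group is a lattice in $G$, hence infinite, and it maps
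  trivially by (b).

  As a measure-preserving action, $X$ is isomorphic to a quotient
  $H/\Lambda'$ by a lattice. By the Howe--Moore theorem \cite{HM}, the
  matrix coefficients of $H$ on the functions of mean zero in
  $L^2(H/\Lambda')$ tend to zero at infinity. Since $G$ is closed in $H$, its
  action is mixing. This is \eqref{part2}.

  For the last assertion, let $L$ be a connected non-compact simple Lie
  group and take $n=\dim L$. The complexified adjoint representation
  $L\to\SL_n(\C)$ has discrete kernel and closed non-compact image. So the
  induced action of $L$ on $X$ is locally free and ergodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fol}]
  Let $L$ be the identity component of the isometry group of $D$, so that
  $D=K\backslash L$ for a connected maximal compact subgroup $K$. The
  adjoint representation embeds $L$ as a closed subgroup of $G=\SL_n(\C)$,
  where $n=\dim L$. Let $X$ be the $G$-manifold with $\pi_1(X)\simeq Q$
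  constructed above. Its stabilizers are discrete and torsion-free, so $K$
  acts freely, and $M:=K\backslash X$ is a closed analytic manifold. An orbit
  map $K\to X$ factors through the simply connected group $G$. Hence
  $\pi_1(M)\simeq\pi_1(X)\simeq Q$.

  The orbits of $L$ descend to the leaves of an analytic foliation $\F$ on
  $M$. The leaf through $Kx$ is $K\backslash L/L_x=D/L_x$, where the
  stabilizer $L_x$ is discrete and torsion-free, and it inherits the metric
  of $D$. For $\xi$ in the Lie algebra $\mathfrak l$ of $L$, let $\xi^\#$ be
  the induced vector field on $X$. Contract the volume form of $X$ with the
  fields $\xi^\#$ for a basis of $\mathfrak l$. Since $L$ is unimodular, the
  result is an $L$-invariant form whose kernel is tangent to the orbits. It
  descends to a holonomy-invariant transverse volume for $\F$. The closed
  two-form is given by Lemma \ref{lem:form} below.
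\end{proof}

We end with the lemma used in the last step, keeping the same notation.

\begin{lemma}\label{lem:form}
  {\rm(A strong symplectic form)} If $D$ is Hermitian, the K\"ahler forms of
  the leaves of $\F$ are the restrictions of a closed two-form on $M$.
\end{lemma}

\begin{proof}
  Let $\mathfrak l=\mathfrak k\oplus\mathfrak p$ be the Cartan
  decomposition. The K\"ahler form of $D$ is given on $\mathfrak p$ by
  $(\xi,\eta)\mapsto\chi([\xi,\eta])$, where $\chi\in\mathfrak l^*$ is
  Killing dual to a suitable element of the center of $\mathfrak k$. In
  particular $\chi$ is $\Ad(K)$-invariant. Choose a $K$-invariant complement
  in $TX$ to the tangent spaces of the $L$-orbits. Define a one-form
  $\alpha$ on $X$ to be zero on this complement and to satisfy
  $\alpha(\xi^\#)=\chi(\xi)$. Then $\alpha$ is $K$-invariant, and for
  $\xi\in\mathfrak k$ Cartan's formula gives
  $\iota_{\xi^\#}d\alpha=-d(\chi(\xi))=0$. So $d\alpha$ descends to a closed
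  two-form on $M$. Since $[\xi^\#,\eta^\#]=-[\xi,\eta]^\#$, we have
  $d\alpha(\xi^\#,\eta^\#)=\chi([\xi,\eta])$, which is the K\"ahler form.
\end{proof}

\begin{remark}
  {\rm(Where the geometric structure is lost)} The right-invariant vector
  fields on $H$ frame $H/\Lambda'$, and the connection for which they are
  parallel is $G$-invariant. So the manifold $X_2$ of Proposition
  \ref{prop:sc} has an invariant analytic connection on the complement of
  the codimension two submanifold $q^{-1}(C)$. The fundamental group of
  this complement is the lattice $\Lambda'$, which is as large as
  Proposition \ref{prop:Gromov} would suggest. However, it is generated by
  meridians of $q^{-1}(C)$, and these are the vanishing cycles.
\end{remark}

\end{document}
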